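\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\def\botimes{\mathbin{\bar{\otimes}}}
\def\Tr{\mathrm{Tr}}

\begin{document}
\title[Amalgamated free product rigidity]{A rigidity result for amalgamated free products\\ of hyperfinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a free product of three or more hyperfinite II$_1$ factors, amalgamated over a mixing masa, remembers the masa and the free components as an abstract factor. It has trivial fundamental group, and it embeds into no amplification of such a product with fewer components. This answers a question of Kunnawalkam Elayavalli and Patchell.
\end{abstract}
\maketitle

\section{Introduction}

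An amalgamated free product is assembled from a family of von Neumann algebras and a common subalgebra, and one may ask which of these data can be read off from the resulting algebra. For \emph{non-amenable} components there is a rich theory, which includes the work of Ozawa \cite{Oz06} (non-prime components), of Ioana--Peterson--Popa \cite{IPP} (components with relative property (T)), of Peterson \cite{Pe} ($L^2$-rigid components), of Chifan--Houdayer \cite{CH} (commuting subalgebras in amalgamated free products) and of Houdayer--Ueda \cite{HU} (components of arbitrary type). For \emph{amenable} components these sources of rigidity are absent, and over the scalars there is nothing to recover: the free product of $k$ copies of the hyperfinite II$_1$ factor $R$ is $L(\mathbb F_k)$ \cite{Dy}, and the recent preprint \cite{OAI} shows that all these factors are isomorphic. Positive results have been obtained by giving up separability \cite{BDIP}, or by keeping an extra piece of structure. Ueda \cite{Ue} keeps the free product state, and recovers amenable type III$_1$ components when their states are weakly mixing. Kunnawalkam Elayavalli and Patchell \cite{KP} keep the amalgam. They consider the factor of a free product of $k$ lamplighter groups amalgamated over the acting group, and show that the maximal amenable extensions of the masa given by that group form a simplex whose dimension determines $k$. They ask whether the factors themselves are isomorphic for different $k$. We show that they are not.

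\medskip
An inclusion $A\subset N$ of tracial von Neumann algebras is \emph{mixing} if $\|E_A(xa_ny)\|_2\to0$ for all $x,y\in N\ominus A$ and every bounded sequence $a_n\in A$ tending weakly to $0$. Let $N_1,\dots,N_k$ be copies of $R$, each containing the same tracial algebra $A$ as a mixing masa. Let $L_1,\dots,L_m$ and $B$ be another such family. The inclusions $A\subset N_i$ need not be isomorphic to each other. The algebras
$$
M:=N_1\star_A\cdots\star_AN_k,\qquad P:=L_1\star_B\cdots\star_BL_m
$$
are II$_1$ factors (see Lemma \ref{L7}). Here is our main result.

\begin{theorem}\label{T1}
Assume that $m\ge3$, and let $t>0$.
\begin{itemize}
\item[(1)] If $P$ is isomorphic to a subfactor of the amplification $M^t$, then $m\le k$.
\item[(2)] If $\pi:P\to M^t$ is an isomorphism, then $t=1$ and $m=k$. Moreover, there are a unitary $w\in M$ and a unique $\kappa\in\mathfrak S_k$ such that $w\pi(B)w^*=A$ and $w\pi(L_j)w^*=N_{\kappa(j)}$ for all $j$.
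\end{itemize}
Conversely, if $m=k$ and $\kappa\in\mathfrak S_k$, then any isomorphisms $L_j\to N_{\kappa(j)}$ that agree on $B$ and map it onto $A$ extend to an isomorphism $P\to M$.
\end{theorem}

Let $K$ be a non-trivial countable amenable group and $G$ a countably infinite abelian group; for instance $K=\mathbb Z/2\mathbb Z$ and $G=\mathbb Z$. Then $L(K\wr G)\cong R$, and $L(G)$ is a mixing masa in it because $G\cap gGg^{-1}$ is finite for $g\notin G$. For $2\le k\le\infty$, let $\Gamma_k$ be the free product of $k$ copies of $K\wr G$ amalgamated over $G$. Since $\Gamma_k\subset\Gamma_l$ for $k\le l$, Theorem \ref{T1} yields the answer to the question of \cite{KP}.

\begin{corollary}\label{C2}
The factor $L(\Gamma_k)$ embeds into an amplification of $L(\Gamma_l)$ if and only if $k\le l$. In particular, the factors $L(\Gamma_k)$, $2\le k\le\infty$, are pairwise non-isomorphic, even after amplification. For $3\le k<\infty$, the fundamental group of $L(\Gamma_k)$ is trivial.
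\end{corollary}

The factors $L(\Gamma_k)$, $k<\infty$, have the Haagerup property and are strongly solid by \cite[Theorem 1.8]{Io}. So neither property (T) nor a large normalizer or commutant can account for this rigidity. Part (1) of Theorem \ref{T1} holds under weaker assumptions; see Lemma \ref{L9}.

\medskip
Let us describe the proof. Its starting point is the idea behind \cite[Lemmas 6 and 7]{Ue}. Amenability supplies invariant objects; weak mixing supplies many almost orthogonal translates of the words that begin with a given letter; hence an invariant object cannot see those words, and an amenable subalgebra is forced towards a single free component. This is a form of Popa's asymptotic orthogonality \cite{Po83}. We use it for central states, as in \cite{BC,Oz15,BH}, and on both sides of the embedding. Applied to $P$, it shows that the amenable algebras $L_j$ point in mutually orthogonal directions (Lemma \ref{L5}). Applied to $M$, it shows that only $k$ directions are available over a subalgebra of $A$ (Lemma \ref{L8}).

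Ueda's weakly mixing action is preserved by hypothesis, whereas here nothing tells us in advance that $B$ is related to $A$. The main new ingredient, which fills this gap, is an inequality on cancellation in free products (Lemma \ref{L6}). It shows that a subalgebra with three independent amenable extensions is rigid for the deformation of \cite{IPP}. The model is the fact that a hyperbolic isometry of a tree fixes only two ends, which Adams \cite{Ad} exploited for amenable equivalence relations.

\medskip
Algebras denoted by Roman capitals have separable predual and carry a faithful normal tracial state $\tau$. We regard $M$ as a subspace of $L^2(M)$. The basic construction $\langle M,e_N\rangle$ is the commutant of the right action of $N$ on $L^2(M)$. It has a trace with $\Tr(xe_Ny)=\tau(xy)$, and it is injective when $N$ is amenable. A functional $\theta$ is \emph{$C$-central} if $\theta(cT)=\theta(Tc)$ for all $c\in C$ and all $T$.

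For $C\subset pMp$ and $N\subset M$, we write $C\preceq_MN$ if there are a projection $q\in C$, a normal $*$-homomorphism $\rho:qCq\to N$ and a non-zero partial isometry $v\in Mq$ with $vc=\rho(c)v$ for $c\in qCq$. By Popa's criterion \cite[section 2]{Po06}, this fails exactly when there are unitaries $c_n\in C$ with $\|E_N(xc_ny)\|_2\to0$ for all $x,y\in M$. It always fails if $C$ is of type II$_1$ and $N$ is of type I.

If $L$ is amenable, its unitary group $\mathcal U(L)$ has a left invariant mean on the bounded $\|\cdot\|_2$-uniformly continuous functions. Indeed, $L$ is generated by an increasing sequence of finite dimensional subalgebras \cite{Co}, and any limit point of the Haar integrals on their unitary groups is such a mean.

\section{A tripod criterion for intertwining}

This section is devoted to the next proposition. It requires no mixing, and $M_1,M_2$ are arbitrary.

\begin{proposition}\label{P3}
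Let $M=M_1\star_AM_2$ with $A$ amenable. Let $P=L_1\star_BL_2\star_BL_3$, where each $L_j$ is amenable and $L_j\not\preceq_{L_j}B$. If $P$ is a von Neumann subalgebra of a corner $pMp$, then $B\preceq_MM_1$ or $B\preceq_MM_2$.
\end{proposition}

We first isolate the averaging argument that underlies \cite[Lemma 6]{Ue} and \cite{Oz15}.

\begin{lemma}\label{L4}
Let $A\subset N$, let $\mathcal B$ be a C$^*$-algebra containing $N$ unitally, and let $s\in\mathcal B$ be a projection with $sxs=E_A(x)s$ for all $x\in N$. Let $C\subset N$ be a von Neumann subalgebra with unit $f$. Let $\theta$ be a $C$-central positive functional on $\mathcal B$ that is normal on $N$ and satisfies $\theta(1-f)=0$. If $y\in N$, and if there are $c_n\in\mathcal U(C)$ with $\|E_A(y^*cc_ny)\|_2\to0$ for every $c\in C$, then $\theta(ysy^*)=0$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is a state and $\|y\|\le1$. For $c\in\mathcal U(C)$ put $X_c:=cysy^*c^*$, so that $\theta(X_c)=\theta(ysy^*)$. If $c,c'\in\mathcal U(C)$ and $b:=E_A(y^*c^*c'y)$, then $X_cX_{c'}=(cyb)(sy^*c'^*)$. By the Cauchy--Schwarz inequality,
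$$
|\theta(X_cX_{c'})|^2\le\theta(ybb^*y^*).
$$
Since $\|b\|\le1$ and $\theta$ is normal on $N$, the right-hand side is small when $\|b\|_2$ is small. Hence, for any $n$, we can inductively choose $n$ unitaries of $C$ whose associated elements $X_1,\dots,X_n$ satisfy $|\theta(X_aX_{a'})|\le1/n$ for $a\ne a'$. With $X:=n^{-1}\sum_aX_a$ we obtain $\theta(ysy^*)^2=\theta(X)^2\le\theta(X^2)\le2/n$.
\end{proof}

For an amalgamated free product $L_1\star_B\cdots\star_BL_m$, a \emph{reduced word} is a non-empty product of elements of the spaces $L_j\ominus B$ with consecutive indices distinct. Let $r_j$ be the projection onto the closed span of the reduced words that begin in $L_j\ominus B$, and put $s_j:=1-r_j$. These projections commute with the left and right actions of $B$, and
\begin{equation}\label{Eq1}
e_B+\sum_jr_j=1,\qquad s_jxs_j=E_B(x)s_j\quad(x\in L_j).
\end{equation}

\begin{lemma}\label{L5}
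Let $P=L_1\star_B\cdots\star_BL_m$ with $L_j\not\preceq_{L_j}B$ for all $j$. Let $\mathcal B$ be an injective von Neumann algebra containing $P$, and let $p$ be the unit of $P$. There are positive $h_1,\dots,h_m\in\mathcal B$ with $\sum_jh_j\le p$ and the following property: $\theta(1-h_j)=0$ for every $L_j$-central positive functional $\theta$ on $\mathcal B$ that is normal on $L_j$ and satisfies $\theta(1-p)=0$.
\end{lemma}

\begin{proof}
By injectivity, the inclusion $P\subset p\mathcal Bp$ extends to a unital completely positive map $\Psi:\mathbb B(L^2(P))\to p\mathcal Bp$. It is automatically $P$-bimodular. Put $h_j:=\Psi(r_j)$. If $\theta$ is as in the statement, then $\theta\circ\Psi$ is $L_j$-central and normal on $L_j$. Lemma \ref{L4}, applied to $B\subset L_j$ with $C=L_j$, $s=s_j$ and $y=1$, gives $\theta(p-h_j)=0$.
\end{proof}

Now let $\widetilde M=M\star_AM'$ be any amalgamated free product. Let $\mathcal X\subset L^2(\widetilde M)$ be the closed span of $A$ and the reduced words that begin in $M'\ominus A$. Multiplication identifies $L^2(M)\otimes_A\mathcal X$ with $L^2(\widetilde M)$. For $T\in\langle M,e_A\rangle$ define
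$$
\lambda(T):=T\otimes1,\qquad\varrho(T):=J\lambda(T^*)J,
$$
where $J\zeta=\zeta^*$. Then $\lambda$ is a normal unital $*$-homomorphism and $\varrho$ is a normal unital $*$-anti-homomorphism. They restrict on $M$ to left and right multiplication, and $\lambda(e_A)$ is the projection onto $\mathcal X$.

Both preserve $\mathcal H^\circ:=L^2(\widetilde M)\ominus L^2(M)$. This space equals $L^2(M)\otimes_A\mathcal Y\otimes_AL^2(M)$, where $\mathcal Y$ is the closed span of the reduced words that begin and end in $M'\ominus A$. On it, $\lambda$ acts on the first leg and $\varrho$ on the last. In particular, \emph{the ranges of $\lambda$ and $\varrho$ commute on $\mathcal H^\circ$}.

In a free product of groups, $uv$ begins as $u$ does unless $u^{-1}$ and $v$ begin in the same way. The next lemma is a Hilbert space version of this fact.

\begin{lemma}\label{L6}
Let $T\in\langle M,e_A\rangle$ with $0\le T\le1$. Let $u,v\in\widetilde M$ be contractions with $uvv^*=u$, and put $u^\circ:=u-E_M(u)$. Then
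$$
\langle\lambda(T)\varrho(T)u^\circ,u^\circ\rangle\le\|\lambda(T)(uv)\|_2+3\|\lambda(T)v\|_2 .
$$
\end{lemma}

\begin{proof}
We claim that, for all $S,T\in\langle M,e_A\rangle$, $x\in\widetilde M\ominus M$ and $v,w\in\widetilde M$,
\begin{equation}\label{Eq2}
\begin{aligned}
&\langle(\varrho(T)x)v,\lambda(S^*)w\rangle-\langle(\lambda(S)\varrho(T)x)v,w\rangle\\
&\qquad=\langle x(\lambda(T)v),\lambda(S^*)w\rangle-\tau\big(w^*(\lambda(S)x)(\lambda(T)v)\big).
\end{aligned}
\end{equation}
The last term makes sense because a product of two elements of $L^2$ lies in $L^1$. Each term is a normal linear functional of $T$, and is separately continuous in $x$ and $v$ for bounded $*$-strong convergence. By Kaplansky's density theorem, we may therefore assume that $T=ye_Az$ with $y,z\in M$, and that $x,v$ lie in the $*$-algebra generated by $M$ and $M'$. For such elements $x,v$, with $E_M(x)=0$, put
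$$
D(x,v):=\lambda(S)(xv)-(\lambda(S)x)v\in L^2(\widetilde M).
$$
Then \eqref{Eq2} will follow from $D(\varrho(T)x,v)=D(x,\lambda(T)v)$.

Since $\lambda(S)$ commutes with $\varrho(M)$ on $\mathcal H^\circ$, we have $D(xy,v)=D(x,yv)$ for $y\in M$. This reduces the problem to $T=e_A$, and there it suffices to show that
$$
D\big(\varrho(e_A)x,(1-\lambda(e_A))v\big)=0=D\big((1-\varrho(e_A))x,\lambda(e_A)v\big).
$$
By linearity, we need only consider a reduced word $x$ containing a letter from $M'\ominus A$, in one of two situations. Either $x$ ends in $M'\ominus A$ and $v$ is a reduced word that begins in $M\ominus A$; or $x$ ends in $M\ominus A$, and $v$ lies in $A$ or is a reduced word that begins in $M'\ominus A$. Write $x=y_0x'$, where $y_0\in M$ and the reduced word $x'$ begins in $M'\ominus A$. In both situations $x'v$ is again a reduced word that begins in $M'\ominus A$. Hence $\lambda(S)(xv)=(Sy_0)x'v=(\lambda(S)x)v$, which proves the claim.

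Apply \eqref{Eq2} with $S=T$, $x=u^\circ$ and $w=uv$. The second inner product equals
$$
\langle\lambda(T)\varrho(T)u^\circ,uvv^*\rangle=\langle\lambda(T)\varrho(T)u^\circ,u^\circ\rangle .
$$
As $\|u^\circ\|_2\le1$ and $\|u^\circ\|\le2$, the absolute values of the other three terms are at most $\|\lambda(T)w\|_2$, $2\|\lambda(T)v\|_2$ and $\|\lambda(T)v\|_2$, respectively.
\end{proof}

We recall the deformation of \cite{IPP} for $M=M_1\star_AM_2$. Take $M':=A\botimes L(\mathbb F_2)$, and write the free generators as $\exp(\mathrm iH_1),\exp(\mathrm iH_2)$ with $-\pi\le H_i\le\pi$. There are trace preserving embeddings $\alpha_t:M\to\widetilde M$ that agree with $\mathrm{Ad}\exp(\mathrm itH_i)$ on $M_i$, and $\|\alpha_t(x)-x\|_2\to0$ as $t\to0$ for every $x\in M$. The map $E_M\circ\alpha_t$ multiplies reduced words of length $n$ by $(\sin(\pi t)/\pi t)^{2n}$, so that $\tau(\alpha_t(x)x^*)\ge\|E_M(\alpha_t(x))\|_2^2$. We will use the following result from \cite[section 4]{IPP}; see also \cite[section 2]{Io}.

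\medskip\noindent
($\ast$) \emph{Let $B\subset pMp$. If there are $0<t<1$ and $c>0$ such that $\tau(\alpha_t(u)u^*)\ge c$ for all $u\in\mathcal U(B)$, then $B\preceq_MM_1$ or $B\preceq_MM_2$.}

\begin{proof}[Proof of Proposition \ref{P3}]
Let $h_1,h_2,h_3\in\langle M,e_A\rangle$ be given by Lemma \ref{L5}, and put $T_j:=1-h_j$. Using a left invariant mean $\mathfrak m_j$ on $\mathcal U(L_j)$, define positive functionals on $\langle M,e_A\rangle$ by
$$
\theta_{j,t}(T):=\int\langle\lambda(T)\alpha_t(v),\alpha_t(v)\rangle\,d\mathfrak m_j(v).
$$
For $y\in M$ we have $\theta_{j,t}(y)=\tau(y\alpha_t(p))$. For $x,v\in\mathcal U(L_j)$ we have $\|\alpha_t(xv)-x\alpha_t(v)\|_2\le\|\alpha_t(x)-x\|_2$. The invariance of $\mathfrak m_j$ thus gives
$$
|\theta_{j,t}(x^*Tx)-\theta_{j,t}(T)|\le2\|T\|\,\|\alpha_t(x)-x\|_2 .
$$
Hence every weak$^*$ limit point of $\theta_{j,t}$ as $t\to0$ is $L_j$-central and equals $\tau(\,\cdot\,p)$ on $M$. By Lemma \ref{L5}, it vanishes at $T_j$. Therefore $\theta_{j,t}(T_j)\to0$.

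Fix $\varepsilon>0$, and choose $0<t<1$ with $\theta_{j,t}(T_j)<\varepsilon^2/2$ for $j=1,2,3$. Let $u\in\mathcal U(B)$ be arbitrary, and put $\zeta:=\alpha_t(u)-E_M(\alpha_t(u))\in\mathcal H^\circ$. Since $u\in\mathcal U(L_j)$ and $T_j^2\le T_j$, the invariance of $\mathfrak m_j$ yields
$$
\int\Big(\|\lambda(T_j)\alpha_t(v)\|_2^2+\|\lambda(T_j)\alpha_t(uv)\|_2^2\Big)\,d\mathfrak m_j(v)\le2\theta_{j,t}(T_j)<\varepsilon^2 .
$$
So there is $v\in\mathcal U(L_j)$ for which both norms are less than $\varepsilon$. Lemma \ref{L6}, applied to $\alpha_t(u)$ and $\alpha_t(v)$, shows that $\langle\lambda(T_j)\varrho(T_j)\zeta,\zeta\rangle\le4\varepsilon$.

On $\mathcal H^\circ$ the positive operators $\lambda(h_j)$ and $\varrho(h_j)$ commute, and therefore
$$
\sum_{j=1}^3\lambda(T_j)\varrho(T_j)=3-\lambda\Big(\sum_jh_j\Big)-\varrho\Big(\sum_jh_j\Big)+\sum_j\lambda(h_j)\varrho(h_j)\ge1 .
$$
This is where three components are needed. We conclude that $\|\zeta\|_2^2\le12\varepsilon$, and hence $\tau(\alpha_t(u)u^*)\ge\tau(p)-12\varepsilon$ for every $u\in\mathcal U(B)$. Taking $\varepsilon<\tau(p)/12$, we can apply ($\ast$).
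\end{proof}

\section{Proof of Theorem \ref{T1}}

We prepare three lemmas in a setting that is stable under tensoring with matrices. In them, $M=N_1\star_A\cdots\star_AN_k$, where $A$ is of type I, each $N_i$ is amenable, and each inclusion $A\subset N_i$ is mixing. The projections $r_i,s_i\in\langle M,e_A\rangle$ now refer to this decomposition of $M$. The first lemma is standard.

\begin{lemma}\label{L7}
The following statements hold.
\begin{itemize}
\item[(1)] Let $N$ be one of $A,N_1,\dots,N_k$. Then $\|E_N(xa_ny)\|_2\to0$ for all $x\in M\ominus N$, $y\in M$ and every bounded weakly null sequence $a_n\in A$.
\item[(2)] Let $C\subset A$ be a diffuse abelian subalgebra with unit $f$, and let $\sigma:C\to A$ be a $*$-homomorphism. If $x\in Mf$ and $xc=\sigma(c)x$ for all $c\in C$, then $x\in A$.
\end{itemize}
In particular, in the setting of Theorem \ref{T1}, $A$ is a singular masa in $M$, and $M$ is a factor.
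\end{lemma}

\begin{proof}
(1) We may assume that $x$ is a reduced word with a letter outside $N$, and that $y$ is a reduced word or lies in $A$. Then $xa_ny$ is a reduced word with a letter outside $N$, unless the last letter $x'$ of $x$ and the first letter $y'$ of $y$ belong to the same component. In that case it becomes such a word once we subtract $E_A(x'a_ny')$ from $x'a_ny'$, and $\|E_A(x'a_ny')\|_2\to0$ by mixing.

(2) The element $x-E_A(x)$ satisfies the same relations, so assume that $E_A(x)=0$. For weakly null $c_n\in\mathcal U(C)$ we get $\|E_A(xx^*)\|_2=\|\sigma(c_n)E_A(xx^*)\|_2=\|E_A(xc_nx^*)\|_2\to0$.
\end{proof}

The next lemma plays the role of \cite[Lemma 7]{Ue}. The operator $d_i$ measures how much of an amenable subalgebra points towards the component $N_i$.

\begin{lemma}\label{L8}
Let $L\subset pMp$ be amenable and of type II$_1$. There are operators $d_i\in L'\cap p\langle M,e_{N_i}\rangle p$, $1\le i\le k$, with $0\le d_i\le p$ and $\Tr(d_i)<\infty$, that have the following property. Let $B\subset L$ be diffuse and abelian, $q\in B$ a projection, $\rho:Bq\to M$ a normal $*$-homomorphism, and $v\in Mq$ a non-zero partial isometry with $vb=\rho(b)v$ for $b\in Bq$. Put $C:=\rho(Bq)$.
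\begin{itemize}
\item[(a)] If $C\subset A$, then $\sum_i\langle d_iv^*,v^*\rangle=\|v\|_2^2$.
\item[(b)] If $C\subset N_i$ and $C\not\preceq_{N_i}A$, then $\langle d_iv^*,v^*\rangle=\|v\|_2^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be a left invariant mean on $\mathcal U(L)$. Then $\theta(T):=\int\langle Tu,u\rangle\,d\mathfrak m(u)$ is an $L$-central positive functional on $\langle M,e_A\rangle$ that equals $\tau(\,\cdot\,p)$ on $M$. Let $(\mathcal H,\xi)$ be its GNS representation; we suppress the representation in the notation. For $u\in\mathcal U(L)$, the map $T\xi\mapsto Tu\xi$ extends to a unitary $R_u$ commuting with $\langle M,e_A\rangle$. Let $\Pi_i$ be the projection onto
$$
\{\eta\in\mathcal H\mid s_ix\eta=0\text{ for all }x\in N_i\}.
$$
It commutes with $N_i$ and with each $R_u$, and $\Pi_i\le r_i$.

Denote by $M_0$ the $*$-algebra generated by $N_1,\dots,N_k$. If a reduced word $w$ begins and ends outside $N_i$, then $r_iwr_i=0$. Since $\Pi_i$ commutes with $N_i$, it follows that
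\begin{equation}\label{Eq3}
\Pi_iy\Pi_i=E_{N_i}(y)\Pi_i\qquad(y\in M_0).
\end{equation}

We have $\|y^*\xi\|^2=\|py\|_2^2$ for $y\in M$. So there is an operator $0\le d_i\le p$ on $L^2(M)$ with
$$
\langle d_iy,y\rangle=\|\Pi_iy^*\xi\|^2\qquad(y\in M).
$$
The right-hand side does not change when $y$ is multiplied on the right by a unitary of $N_i$, or on the left by a unitary of $L$. Hence $d_i\in L'\cap\langle M,e_{N_i}\rangle$.

\medskip
We check that $d_i$ has finite trace. Write $e:=e_{N_i}$, and let $c=\sum_ay_aey_a^*$ be a finite sum with $y_a\in M_0$. By \eqref{Eq3},
$$
\Big\|\sum_ay_a\Pi_iy_a^*\Big\|=\big\|[\Pi_iy_a^*y_b\Pi_i]_{a,b}\big\|\le\big\|[E_{N_i}(y_a^*y_b)]_{a,b}\big\|=\|c\| .
$$
Therefore $\Tr(d_ic)=\sum_a\|\Pi_iy_a^*\xi\|^2\le\|c\|$. The span of $M_0eM_0$ is a weakly dense $*$-subalgebra of $\langle M,e\rangle$. For $X$ in this span, $XX^*$ is a sum of the above form, as one sees by taking the square root of a positive matrix over $N_i$. By Kaplansky's theorem, such sums $c$ with $\|c\|\le1$ approximate $1$ weakly. The lower semicontinuity of $\Tr$ gives $\Tr(d_i)\le1$.

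\medskip
Now let $B,q,\rho,v$ be as in the statement, and put $\eta:=v\xi$. Then $\|\eta\|=\|v\|_2$ and $\langle d_iv^*,v^*\rangle=\|\Pi_i\eta\|^2$. The functional $\theta(v^*\cdot v)$ defined by $\eta$ is $C$-central, is normal on $M$, and vanishes at $1-\rho(q)$.

In case (b), Lemma \ref{L4} gives $s_iy^*\eta=0$ for every $y\in N_i$. That is, $\Pi_i\eta=\eta$.

In case (a), the diffuse algebra $C$ contains a weakly null sequence of unitaries. By mixing, Lemma \ref{L4} gives $s_iy^*\eta=0$ for every $i$ and every $y\in N_i\ominus A$. For $x\in N_i$ and $x^\circ:=x-E_A(x)$ we obtain, using \eqref{Eq1},
$$
s_ixr_i\eta=s_ix^\circ r_i\eta=s_ix^\circ\eta=0 .
$$
Thus $r_i\eta=\Pi_i\eta$. Finally, $L\not\preceq_MA$ because of the types of these algebras. So Lemma \ref{L4}, applied to $\theta$, $A\subset M$, $L$, $s=e_A$ and $y=v^*$, gives $e_A\eta=0$. Hence $\|\eta\|^2=\sum_i\|r_i\eta\|^2=\sum_i\|\Pi_i\eta\|^2$.
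\end{proof}

Combining this with section 2, we can count components.

\begin{lemma}\label{L9}
Let $P=L_1\star_B\cdots\star_BL_m$ with $m\ge3$, where $B$ is diffuse and abelian and each $L_j$ is amenable and of type II$_1$. Assume that $P$ is a von Neumann subalgebra of $pMp$. Then $B\preceq_MA$ and $m\le k$. Moreover, the operators $d_{j,i}$ that Lemma \ref{L8} associates with $L_j$ satisfy $d_{j,i}d_{j',i}=0$ for $j\ne j'$.
\end{lemma}

\begin{proof}
Fix $i$, and apply Lemma \ref{L5} to the injective algebra $\langle M,e_{N_i}\rangle$. The functional $\Tr(d_{j,i}\,\cdot\,)$ is normal and $L_j$-central, and it vanishes at $1-p$. So it vanishes at $1-h_j$, which means that $h_jd_{j,i}=d_{j,i}$. Since $\sum_jh_j\le1$, the operators $d_{1,i},\dots,d_{m,i}$ have mutually orthogonal supports. In particular,
\begin{equation}\label{Eq4}
\sum_{j=1}^md_{j,i}\le1\qquad(1\le i\le k).
\end{equation}

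Suppose that $B\not\preceq_MA$, as witnessed by $b_n\in\mathcal U(B)$. With matrix units $e_{il}$ of $\mathbb M_k$, we have
$$
\mathbb M_k\otimes M=M_1\star_{A_0}M_2,
$$
where $M_1:=\bigoplus_ie_{ii}\otimes N_i$, $M_2:=\mathbb M_k\otimes A$ and $A_0:=\bigoplus_ie_{ii}\otimes A$. Indeed, $M_1$ and $M_2$ generate the left-hand side. An alternating product of elements of $M_1\ominus A_0$ and $M_2\ominus A_0$ is either an off-diagonal matrix over $A$ or a matrix whose entries are sums of reduced words, and so it is orthogonal to $A_0$.

Apply Proposition \ref{P3} to $e_{11}\otimes(L_1\vee L_2\vee L_3)$. The sequence $b_n$ shows that $e_{11}\otimes B\not\preceq M_2$, and hence $e_{11}\otimes B\preceq M_1$. The polar part of a non-zero entry of an intertwiner then gives $B\preceq_MN_i$ for some $i$.

Let $q$, $\rho:Bq\to N_i$ and $v$ witness this. The support $f$ of $E_{N_i}(vv^*)$ commutes with $\rho(Bq)$ and satisfies $fv=v$, so we may assume that $\rho(q)=f$. For $x,y\in N_i$,
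$$
E_A\big(x\rho(b_nq)E_{N_i}(vv^*)y\big)=E_A(xvb_nv^*y)\longrightarrow0
$$
in $\|\cdot\|_2$. Since $E_{N_i}(vv^*)N_i$ is $\|\cdot\|_2$-dense in $fN_i$, we get $\rho(Bq)\not\preceq_{N_i}A$. By Lemma \ref{L8}(b), $\langle d_{j,i}v^*,v^*\rangle=\|v\|_2^2$ for every $j$. This contradicts \eqref{Eq4}.

Hence $B\preceq_MA$. Let $v$ be a partial isometry witnessing this. Lemma \ref{L8}(a) and \eqref{Eq4} give
$$
m\|v\|_2^2=\sum_{j=1}^m\sum_{i=1}^k\langle d_{j,i}v^*,v^*\rangle\le k\|v\|_2^2 .
$$
Thus $m\le k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The factor $M^t$ is a corner of $\mathbb M_n\otimes M$ for some $n$. The latter is the free product of the $\mathbb M_n\otimes N_i$ amalgamated over $\mathbb M_n\otimes A$, and these inclusions are mixing. So (1) follows from Lemma \ref{L9}.

We turn to (2). By (1) we have $k\ge m\ge3$. Since $M\cong P^{1/t}$, we also have $k\le m$, and the roles of $M$ and $P$ are symmetric. It therefore suffices to treat the case $t\le1$. We identify $P$ with $pMp$ by $\pi$, where $\tau(p)=t$.

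\medskip
The first step is to conjugate $B$ onto a corner of $A$. Let $z\in B$ be a non-zero projection. The algebras $zL_jz$ are free over $Bz$, so Lemma \ref{L9} gives $Bz\preceq_MA$. Let $q\le z$, $\rho$ and $v$ witness this. Since $B$ is a masa in $pMp$, we have $v^*v\in Bz$. Since $vv^*$ commutes with the diffuse algebra $\rho(Bq)$, Lemma \ref{L7}(2) gives $vv^*\in A$. Then $vBv^*\subset Avv^*$, and equality holds because $vBv^*$ is maximal abelian in $vv^*Mvv^*$.

By a maximality argument, there are partial isometries $v_a\in M$ with $v_a^*v_a\in B$, $v_av_a^*\in A$, $v_aBv_a^*=Av_av_a^*$ and $\sum_av_a^*v_a=p$. For $a\ne b$, the partial isometry $v_a^*v_b\in P$ conjugates a corner of $B$ onto an orthogonal corner of $B$. By Lemma \ref{L7}(2), applied to $B\subset P$, it lies in $B$ and so is zero. Hence $\sum_av_a$ is a partial isometry, which we extend to a unitary of $M$. After conjugating by this unitary, we may assume that
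$$
p\in A\qquad\text{and}\qquad B=Ap .
$$

\medskip
The second step is to locate the components. Fix $j$. By Lemma \ref{L8}(a) with $v=p$, there is an index $i=\kappa(j)$ with $d:=d_{j,i}\ne0$. Write $e:=e_{N_i}$, take weakly null $a_n\in\mathcal U(B)$, and let $x\in M\ominus N_i$. The sequence $X_n:=a_nxex^*a_n^*$ is bounded in $L^2(\langle M,e\rangle,\Tr)$. It is weakly null, because Lemma \ref{L7}(1) gives
$$
\Tr(y'eyX_n)=\tau\big(E_{N_i}(x^*a_n^*y')E_{N_i}(ya_nx)\big)\longrightarrow0\qquad(y,y'\in M).
$$
As $d$ is square integrable and commutes with $a_n$, we get $\langle dx,x\rangle=\Tr(dX_n)\to0$. Thus $d=ede=ae$ for some non-zero $a\in pN_ip$.

The functional $y\mapsto\Tr(dy)=\tau(ay)$ on $M$ is $L_j$-central. So $a\in L_j'\cap P\subset B\subset L_j$, and $a$ is a multiple of $p$ because $L_j$ is a factor. Therefore $pe$ commutes with $L_j$. Applying this to the vector $1\in L^2(M)$ gives $L_j\subset pN_{\kappa(j)}p$. We have also seen that $d_{j,\kappa(j)}$ is a non-zero multiple of $pe_{N_{\kappa(j)}}$. By the last assertion of Lemma \ref{L9}, $\kappa$ is injective, and hence a permutation.

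\medskip
The last step is to show that $p=1$. The expectation $E_A$ restricts to $E_B$ on $P$. So the reduced words of $P$ are reduced words of $M$ with letters in the spaces $p(N_i\ominus A)p$. Together with $B$, they span a dense subspace of $L^2(pMp)$. Applying $E_{N_{\kappa(j)}}$, we obtain $L_j=pN_{\kappa(j)}p$.

Suppose that $p\ne1$. Choose a non-zero projection $f\in A(1-p)$ with $\tau(f)\le\tau(p)$. Choose partial isometries $x\in pN_1$ and $y\in N_2p$ with $x^*x=yy^*=f$. Then $E_A(x)=E_A(y)=0$, so $xy\in pMp$ is a non-zero reduced word. It is orthogonal to $B$, and to all reduced words except possibly those of the form $x'y'$ with $x'\in N_1\ominus A$ and $y'\in N_2\ominus A$. If such a word has $x'=x'p$, then
$$
\langle xy,x'y'\rangle=\tau\big(y'^*E_A(x'^*x)y\big)=0,
$$
since $E_A(x'^*x)\in pAf=\{0\}$. Thus $xy$ is orthogonal to $L^2(pMp)$, which is absurd. Hence $p=1$, that is, $t=1$.

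Two unitaries $w$ as in the statement differ by a unitary normalizing $A$. That unitary lies in $A$ and so preserves each $N_i$. This gives the uniqueness of $\kappa$.

For the converse, the given isomorphisms preserve the traces and hence intertwine $E_B$ with $E_A$. So they extend to the amalgamated free products.
\end{proof}

\section{Concluding Remarks}

Take $A=\mathbb C$ and $M_1=M_2=L(\mathbb Z)$ in Proposition \ref{P3}. Together with the proof of Lemma \ref{L9}, it shows that a diffuse abelian subalgebra of $L(\mathbb F_2)$ cannot have three amenable extensions of type II$_1$ that are free over it. This also follows from the Peterson--Thom conjecture, which was proved with random matrices \cite{Ha,BeCa,BoCo} and excludes even two such extensions. Our argument allows a diffuse amalgam, but it does not reach two extensions. Corollary \ref{C2} is unaffected by this, since one of any two different numbers $k,l\ge2$ is at least $3$. The following question, however, remains unanswered here.

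\begin{question}
Does the conclusion of Theorem \ref{T1}(2) hold when $m=k=2$? In particular, is the fundamental group of $L(\Gamma_2)$ trivial?
\end{question}

For three or more components, Theorem \ref{T1} determines all symmetries of $M$ in terms of those of the components. The next statement is the counterpart of \cite[Corollary 2]{Ue}, with no state or subalgebra required to be preserved.

\begin{proposition}
Let $A\subset R$ be a mixing masa, and let $M$ be the free product of $k$ copies of $R$ amalgamated over $A$, where $3\le k<\infty$. Let $\mathcal G$ be the group of $k$-tuples of automorphisms of $R$ that preserve $A$ globally and have the same restriction to $A$. Then
$$
\mathrm{Out}(M)\cong(\mathcal G\rtimes\mathfrak S_k)\big/\{(\mathrm{Ad}\,a,\dots,\mathrm{Ad}\,a)\mid a\in\mathcal U(A)\}.
$$
\end{proposition}

\begin{proof}
By Theorem \ref{T1}, the group $\mathcal G\rtimes\mathfrak S_k$ acts faithfully on $M$ and maps onto $\mathrm{Out}(M)$. An inner automorphism in this group is implemented by a unitary normalizing $A$, and that unitary lies in $A$ by Lemma \ref{L7}.
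\end{proof}

\end{document}
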